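\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\sing}{\mathfrak{S}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{ques}[lem]{Question}
\newtheorem{thm}[lem]{Theorem}

\title{Rational points and unipotent sections\\
of the projective line minus three points}
\author{Claude}
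\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a number field and let $X=\mathbf{P}^1\setminus\{0,1,\infty\}$.
A point of $X(F)$ gives a torsor under the motivic unipotent fundamental group
of~$X$, and the class of this torsor satisfies a cubic equation at each prime
of~$F$. We show that there are no other constraints: in every depth, the Zariski
closure of the classes of rational points is the whole subset of the motivic
Selmer scheme cut out by these local equations. Thus the unipotent analogue of
the section conjecture holds for~$X$ up to Zariski closure. The main step, which
uses the circle method, determines all polynomial relations between the prime
factorizations of $x$ and $1-x$, even when the coefficients are allowed to be
continuous functions of~$x$.
\end{abstract}

\section{Introduction and results}

Grothendieck's section conjecture predicts that, apart from a contribution of
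the cusps, every torsor under the fundamental group of a hyperbolic curve over a
number field is the torsor of paths to a rational point. Kim~\cite{kim} replaced
the fundamental group by its unipotent quotients. The torsors are then
parametrized by an algebraic variety, the Selmer scheme, and Kim used it to
reprove Siegel's theorem for $X=\mathbf{P}^1\setminus\{0,1,\infty\}$ over~$\Q$.
Later work has made the Selmer scheme of~$X$ motivic and explicit~\cite{dcw},
and has made it smaller by imposing local conditions~\cite{betts-dogra}. All of
this gives upper bounds for the set of classes of points. In this article we
prove the matching lower bound, for~$X$ over any number field and in any depth:
the local conditions are the only algebraic conditions satisfied by the classes
of all rational points.

To explain this we need some notation. Let $F$ be a number field with ring of
integers~$\OO$. Let $V=F^\times\otimes\Q$, written additively, and let $[x]\in V$
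be the class of $x\in F^\times$. A subscript $\R$ or $\C$ denotes extension of
scalars. The valuation $v_\pp$ at a prime~$\pp$ extends linearly to~$V_\C$. For a
finite set of primes~$S$, let $V(S)\subset V$ be the span of the $S$-units. By a
{\em polynomial} on a vector space, possibly of infinite dimension, we mean a
finite sum of functions $y\mapsto B(y,\dots,y)$ with $B$ multilinear. The
Zariski topology is defined by these polynomials.

We use the following facts from~\cite{dg}. The category of mixed Tate motives
over~$F$ has a canonical fibre functor over~$\Q$, whose automorphism group is
$U\rtimes\mathbf{G}_m$ with $U$ pro-unipotent. The ring of functions on~$U$ is a
graded Hopf algebra $\cA=\bigoplus_{m\ge0}\cA_m$. We have $\cA_0=\Q$ and
$\cA_1=V$, and the primitive elements of~$\cA_m$ form the group
$\mathrm{Ext}^1(\Q(0),\Q(m))=K_{2m-1}(F)\otimes\Q$. Let $\Pi$ be the group scheme
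of group-like power series in two non-commuting letters $e_0,e_1$, which
correspond to the forms $dz/z$ and $dz/(z-1)$. Let $\Pi_r$ be its quotient by the
words of length greater than~$r$, and let $\lie_m$ be the space of Lie
polynomials of degree~$m$. The fibre functor takes the motivic fundamental group
of~$X$, based at the unit tangent vector at~$0$, to~$\Pi$. So $U$ acts on~$\Pi$,
sending a word to itself plus longer words.

For $x\in X(F)$, the fibre functor takes the motivic torsor of paths from the
base point to~$x$ to the trivial right $\Pi$-torsor, with an action of~$U$ that
depends on~$x$. The orbit map $u\mapsto u\cdot1$ is a series
$c(x)=\sum_w c_w(x)\,w$ with $c_w(x)\in\cA_{|w|}$, where $|w|$ is the length of
the word~$w$. The $c_w(x)$ are the motivic multiple polylogarithms in one
variable. In particular $c_{e_0}(x)=[x]$ and $c_{e_1}(x)=[1-x]$. For $r\ge1$ and
a $\Q$-algebra~$R$, let
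$$
\Sel_r(R)\subset\bigoplus_{|w|\le r}\cA_{|w|}\otimes R
$$
be the set of families $c=(c_w)$ for which $\sum c_w w$ defines a morphism
$U_R\to\Pi_{r,R}$ satisfying the cocycle identity
\begin{equation}\label{eqn:cocycle}
c(uu')=c(u)\cdot u\big(c(u')\big).
\end{equation}
This is the motivic Selmer scheme of depth~$r$, with ramification allowed at any
finite set of primes (cf.~\cite{dcw}). The truncation of $c(x)$, which we denote
by the same symbol, lies in $\Sel_r(\Q)$.

The map $x\mapsto c(x)$ is far from surjective. Already for $r=1$, its image
meets each $V(S)\times V(S)$ in a finite set, by Siegel's theorem. The following
question takes the place of the section conjecture in this setting.

\begin{ques}\label{ques}
What is the Zariski closure of $\{c(x):x\in X(F)\}$ in $\Sel_r(\C)$?
\end{ques}

We say that a pair $(a,b)\in V_\C\times V_\C$ is {\em admissible} if
\begin{equation}\label{eqn:local}
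v_\pp(a)\,v_\pp(b)\,\big(v_\pp(a)-v_\pp(b)\big)=0
\qquad\text{for every prime }\pp,
\end{equation}
and that $c\in\Sel_r(\C)$ is admissible if $(c_{e_0},c_{e_1})$ is. These are the
local conditions that occur in the refined Selmer schemes of Betts and
Dogra~\cite{betts-dogra}.

\begin{lem}\label{lem:adm}
Let $R=\R$ or~$\C$. A pair $(a,b)\in V_R\times V_R$ is admissible if and only if
there are disjoint finite sets of primes $S_1,S_2,S_3$ and elements
$w_\ell\in V(S_\ell)_R$ such that $a=w_1-w_3$ and $b=w_2-w_3$.
\end{lem}

\begin{proof}
For a pair of this form, $v_\pp(b)=0$ on~$S_1$, $v_\pp(a)=0$ on~$S_2$, and
$v_\pp(a)=v_\pp(b)$ elsewhere. Conversely, let $(a,b)$ be admissible. Define
$S_1$ by $v_\pp(a)\ne0=v_\pp(b)$, define $S_2$ by $v_\pp(b)\ne0=v_\pp(a)$, and
define $S_3$ by $v_\pp(a)=v_\pp(b)\ne0$. As the class group is finite, there is a
$w_3\in V(S_3)_R$ with $v_\pp(w_3)=-v_\pp(a)$ on~$S_3$. Take $w_1=a+w_3$ and
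$w_2=b+w_3$.
\end{proof}

\begin{prop}\label{prop:easy}
The admissible elements of $\Sel_r(\C)$ form a Zariski closed set that contains
$c(x)$ for every $x\in X(F)$.
\end{prop}

\begin{proof}
Being group-like, and the identities~(\ref{eqn:cocycle}) and~(\ref{eqn:local}),
are polynomial conditions on the~$c_w$. Since $x+(1-x)=1$, two of the numbers
$v_\pp(x)$, $v_\pp(1-x)$ and $0$ are equal.
\end{proof}

The known results nearest to a converse say that polylogarithms generate many
periods. Brown~\cite{brown:mtz} showed that the single torsor of paths between
the tangential points at $0$ and~$1$ gives all periods of mixed Tate motives
over~$\Z$. Kupers, Rudenko and Sierra~\cite{krs} recently showed that $\cA$ is
spanned by iterated integrals on the projective line with arbitrary punctures
in~$F$. Neither result describes how the torsor varies with the point on a fixed
curve. Our main result does so for~$X$.

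Let $F_\infty=F\otimes\R$, let $G$ be the identity component
of~$F_\infty^\times$, and let $\Omega_0=\{t\in G:1-t\in G\}$.

\begin{thm}\label{thm:main}
Let $F$ be a number field, let $r\ge1$, and let $\Omega$ be a non-empty open
subset of~$\Omega_0$. Then the Zariski closure of $\{c(x):x\in F\cap\Omega\}$ is
the set of all admissible elements of $\Sel_r(\C)$. In particular, this set is
the answer to Question~\ref{ques}.
\end{thm}

The proof is given in Section~\ref{sec:proofs}.

\begin{cor}\label{cor:main}
(i) Every admissible $c\in\Sel_r(\Q)$ is a finite sum $\sum n_x\,c(x)$ over
points $x\in X(F)$, with $n_x\in\Q$ and $\sum n_x=1$.\\
(ii) Let $m\ge2$, let $\xi\in K_{2m-1}(F)\otimes\Q$, and let
$y=\sum y_w w\in\lie_m$. Then there is a divisor $\sum n_x(x)$ on $X(F)$, with
rational coefficients, such that $\sum n_xc_w(x)$ is zero for all words with
$|w|<m$ and equals $y_w\,\xi$ for all words with $|w|=m$.
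\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, a linear form that vanishes on all the $c(x)$ vanishes
on~$c$. So $c$ lies in their span, and the coefficient of the empty word gives
$\sum n_x=1$. For~(ii), note that $1+\xi y$ is an admissible element of
$\Sel_m(\Q)$, because $\xi$ is primitive and $\exp(\lie_m)$ is central in~$\Pi_m$
and fixed by~$U$. Apply~(i) to $1+\xi y$ and to~$1$, and subtract.
\end{proof}

Part~(i) says that every unipotent section allowed by the local conditions comes
from a zero-cycle of degree one, with rational coefficients, supported on
rational points. Part~(ii) is modelled on the conjecture of Zagier~\cite{zagier}
(see also \cite{bd,gr}), which concerns the words with a single letter~$e_1$. We
make no separate claim about that case; the point here is that the words are
arbitrary and are all controlled at once.

The limits of Theorem~\ref{thm:main} should be stated. It does not prove the
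section conjecture, which is about profinite torsors and individual points. It
says nothing about the $S$-integral points for a fixed~$S$, since the points that
we construct involve large auxiliary primes. It is also ineffective, because we
use a theorem of Siegel--Walfisz type.

The theorem rests on a statement in which no motives occur. Let $\Sigma$ be a set
of embeddings $F\to\C$, one for each archimedean place. Define
$\Log:F_\infty^\times\to\R^\Sigma$ by $\Log t=(\log|\sigma t|)_\sigma$, and use
the same name for the induced linear map on~$V_\R$.

\begin{prop}\label{prop:indep}
Let $\Omega\subset\Omega_0$ be open. Let $\Phi(a,b;t)$ be a finite sum of
products of a real polynomial in $(a,b)\in V_\R\times V_\R$ and a continuous real
function of $t\in\Omega$. Suppose that
$$
\Phi([x],[1-x];x)=0\qquad\text{for all }x\in F\cap\Omega .
$$
Then $\Phi(a,b;t)=0$ whenever $t\in\Omega$ and $(a,b)\in V_\R\times V_\R$ is an
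admissible pair with $\Log a=\Log t$ and $\Log b=\Log(1-t)$.
\end{prop}

We prove this by studying the solutions of $B_1+B_2=B_3$ in which each $B_\ell$
is a product of many primes of comparable size. We show that any bounded number
of these primes are nearly independent of each other and of the ratio $B_1/B_3$.
A second moment computation then gives the proposition. Zagier~\cite{zagier}
already used the abundance of solutions with small prime factors, proved by
Erd\H{o}s, Stewart and Tijdeman~\cite{est}, to produce relations among
polylogarithms. Such solutions have been counted over~$\Q$ by the circle method
in \cite{ls,harper}. Our count follows Vinogradov's treatment of the three primes
theorem, and the exceptional moduli are removed by a duality argument of the kind
used by Hal\'asz and Montgomery.

\section{Proofs}\label{sec:proofs}

We first establish a counting lemma, then deduce Proposition~\ref{prop:indep}
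from it, and finally prove Theorem~\ref{thm:main}.

Let $d=[F:\Q]$. On $F_\infty$, let $\|t\|=\max_\sigma|\sigma t|$, let $\Nm$ be
the absolute value of the norm, and let $dt$ be the Lebesgue measure for which
$\OO$ has covolume one. Then $d^\times t=dt/\Nm t$ is a Haar measure on~$G$. Let
$$
H=\{A=(A_1,A_2,A_3)\in G^3:A_1+A_2=A_3\},\qquad
dA=\frac{dA_1\,dA_2}{\Nm(A_1A_2A_3)} .
$$
A {\em prime element} is a generator of a non-zero prime ideal of~$\OO$. We use
Mitsui's prime number theorem~\cite{mitsui}, in the form given
in~\cite[\S1.2]{kai}. It says that for each fixed~$B$ there is a $c>0$ such that
\begin{equation}\label{eqn:mitsui}
\sum_{\substack{q\in C\text{ a prime element}\\ q\equiv b\bmod\qq}}\log\Nm q
=\frac{c_F\vol(C)}{|(\OO/\qq)^\times|}+O\big(Y^de^{-c\sqrt{\log Y}}\big),
\end{equation}
uniformly for convex open sets $C\subset\{\|t\|<Y\}$, ideals~$\qq$ of norm less
than $(\log Y)^B$, and invertible classes~$b$. Here $c_F>0$ depends only on~$F$.

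Fix smooth, compactly supported functions $\omega_1,\omega_2,\omega_3\ge0$ on~$G$
with $\int\omega_\ell\,d^\times t=1$, whose supports have disjoint images
under~$\Nm$. For large~$Y$, let $\cP_\ell$ be the set of prime elements~$q$ with
$\omega_\ell(q/Y)>0$. Let $\mu_\ell$ be the probability measure on~$\cP_\ell$
proportional to $\omega_\ell(q/Y)(\Nm q)^{-1}\log\Nm q$.

\begin{lem}\label{lem:count}
Fix integers $s\ge1$ and $k>5s$, and let $\rho_\ell$ be the $(k-s)$-fold
convolution of~$\omega_\ell$ on~$G$. There are subsets
$\cP'_\ell\subset\cP_\ell$, with $\mu_\ell(\cP'_\ell)\to1$ as $Y\to\infty$, that
have the following property.

Fix pairwise coprime $\kappa_1,\kappa_2,\kappa_3\in\OO\cap G$ whose product is
divisible by every prime of norm~$2$, and a continuous, compactly supported
function~$\psi$ on~$H$. Let $q_{\ell,i}\in\cP'_\ell$ be given for $i\le s$. For
$s<i\le k$, let the $q_{\ell,i}$ be independent random elements whose law is
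$\mu_\ell$ conditioned on~$\cP'_\ell$. Put
$$
B_\ell=\kappa_\ell\prod_{i\le k}q_{\ell,i},\qquad
\tau_\ell=\kappa_\ell\prod_{i\le s}(q_{\ell,i}/Y).
$$
Then, as $Y\to\infty$ and uniformly in the given primes,
\begin{equation}\label{eqn:count}
Y^{kd}\,\E\big[1_{B_1+B_2=B_3}\,\psi(B/Y^k)\big]
=\sing(\kappa)\int_H\psi(A)\prod_{\ell}\rho_\ell(A_\ell/\tau_\ell)\,dA+o(1),
\end{equation}
where $\sing(\kappa)>0$ depends only on the~$\kappa_\ell$.
\end{lem}

\begin{proof}
Put $L=\log Y$ and $M=Y^{k-s}$, so that $M\ge Y^{4s+1}$. Implied constants may
depend on everything except $Y$ and the given primes. Let $\OO^\vee$ be the
inverse different, let $\T=F_\infty/\OO^\vee$ with its Haar measure of mass one,
and let $e(t)=\exp(2\pi i\Tr t)$. For a function~$f$ on~$\OO$ put
$\hat f(\theta)=\sum_nf(n)e(\theta n)$, where $\theta\in\T$.

All the functions on~$\OO$ below are supported in a ball of radius $O(M)$. Choose
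a Schwartz function $W\ge0$ on~$F_\infty$ such that $W(n/M)\ge1$ on this ball,
and whose Fourier transform is supported in the unit ball. By Poisson summation,
\begin{equation}\label{eqn:W}
\sum_nW(n/M)e(\theta n)\ \text{ is $O(M^d)$, and is $0$ unless $\theta$ is
within $1/M$ of }0.
\end{equation}
Hence, if the points $\theta_i\in\T$ are more than $1/M$ apart, we have the two
dual inequalities
\begin{equation}\label{eqn:sieve}
\sum_nW(n/M)\Big|\sum_ib_ie(\theta_in)\Big|^2\ll M^d\sum_i|b_i|^2,
\qquad
\sum_i|\hat f(\theta_i)|^2\ll M^d\|f\|_2^2 .
\end{equation}

\medskip\noindent{\em Step 1: a model for products of primes.}
Let $\nu_\ell$ be the law of a product of $k-s$ independent elements with
law~$\mu_\ell$. By~(\ref{eqn:mitsui}) we have $\mu_\ell(q)\ll LY^{-d}$. An ideal
has $O(1)$ generators in~$\cP_\ell$, so $\nu_\ell(n)\ll L^kM^{-d}$.

For a torsion point $\xi\in\T$, let $\qq(\xi)\subset\OO$ be its annihilator, and
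let $\lambda(\xi)$ be the mean of $e(\xi b)$ over $b\in(\OO/\qq(\xi))^\times$.
Thus $\lambda(\xi)=\prod_{\pp\mid\qq(\xi)}(1-\Nm\pp)^{-1}$ if $\qq(\xi)$ is
squarefree, and $\lambda(\xi)=0$ otherwise. Put $r_\ell=\rho_\ell/\Nm$ and
$$
\delta=L^{-3k-3},\qquad R=L^{2k+3}\delta^{-2},\qquad Q=R^{d^2+1},
$$
and define
$$
\nu^\sharp_\ell(n)=M^{-d}\,r_\ell(n/M)\sum_{\Nm\qq(\xi)\le Q}\lambda(\xi)e(-\xi n).
$$
There are $O(Q^2)$ points~$\xi$ in this sum, they are $\gg Q^{-2}$ apart, and
$\sum\lambda(\xi)^2\ll L$. So~(\ref{eqn:sieve}) and the bound for $\nu_\ell(n)$
give
\begin{equation}\label{eqn:l2}
\|\nu_\ell\|_2^2+\|\nu_\ell^\sharp\|_2^2\ll L^kM^{-d}.
\end{equation}
We show next that
\begin{equation}\label{eqn:unif}
\hat\nu_\ell(\theta)-\hat\nu^\sharp_\ell(\theta)\ll\delta
\qquad\text{for all }\theta\in\T.
\end{equation}

Call $\theta$ major if $\theta=\xi+\beta$ with $\Nm\qq(\xi)\le Q$ and
$\|\beta\|\le Q/M$. Let $\hat r_\ell(y)=\int r_\ell(t)e(yt)\,dt$. By Poisson
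summation and the rapid decay of~$\hat r_\ell$, the value
$\hat\nu_\ell^\sharp(\theta)$ is $\lambda(\xi)\hat r_\ell(M\beta)+O(\delta)$ if
$\theta$ is major, and is $O(\delta)$ if not.

Suppose that $\theta$ is major. Divide $F_\infty$ into cubes of side
$\eta=e^{-c'\sqrt L}$, with $c'>0$ small. Let $q$ have law~$\mu_\ell$. Let $t$
have law $\omega_\ell\,d^\times t$, and let $b$ be uniform in
$(\OO/\qq(\xi))^\times$ and independent of~$t$. By~(\ref{eqn:mitsui}), the joint
law of the cube containing $q/Y$ and the class of~$q$ is within $O(\eta)$, in
total variation, of the joint law of the cube containing~$t$ and the class~$b$.
Applying this to each of the $k-s$ factors, we get
$\hat\nu_\ell(\theta)=\lambda(\xi)\hat r_\ell(M\beta)+O(Q\eta)$, which
gives~(\ref{eqn:unif}) in this case.

It remains to show that $\theta$ is major if $|\hat\nu_\ell(\theta)|\ge\delta$.
Write the product as $n'n''$, where $n'$ is its first factor. Let
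$\epsilon_1=1,\epsilon_2,\dots,\epsilon_d$ be a basis of~$\OO$, and fix~$j$. For
some choice of the coordinates of~$n'$ other than the first, and of the
coordinates of~$n''$ other than the $j$-th, we obtain
$$
\Big|\sum_{|x|\ll Y}\ \sum_{|y|\ll M/Y}a_xb_y\exp(2\pi i\beta_jxy)\Big|
\gg\delta L^{-k}M,\qquad\beta_j=\Tr(\theta\epsilon_j),
$$
with $|a_x|,|b_y|\le1$. By Dirichlet's theorem there is a reduced fraction $g/h$
with $1\le h\le M/R$ and $|\beta_j-g/h|\le R/(hM)$. By Vinogradov's estimate for
bilinear sums (see~\cite[Ch.~13]{ik}), the left side is
$$
\ll ML\,(1/h+1/Y+Y/M+h/M)^{1/2}.
$$
Our choice of~$R$ therefore forces $h\le R$. The $\beta_j$ are the coordinates
of~$\theta$ in a basis of~$\OO^\vee$. So $\theta$ is within $O(R/M)$ of a point
killed by a positive integer at most~$R^d$, and $\theta$ is major. This
proves~(\ref{eqn:unif}).

\medskip\noindent{\em Step 2: removing a few primes.}
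For non-zero $v\in\OO$, let $\T[v]$ be the kernel of multiplication by~$v$. It
has $\Nm v$ points, which are $\gg1/\|v\|$ apart. Define a norm by
$$
\|f\|_{(v)}^2=\max_{\theta\in\T}\sum_{\xi\in\T[v]}|\hat f(\theta+\xi)|^2 .
$$
Let $\varepsilon=L^{-k-1}$. Call $v$ a modulus if it is a product of $2s$
elements of $\cP_1\cup\cP_2\cup\cP_3$. Call a modulus bad if
$\|\nu_\ell-\nu_\ell^\sharp\|_{(v)}>\varepsilon$ for some~$\ell$.

Suppose that $v_1,\dots,v_J$ are pairwise coprime moduli that are bad for the
same $f=\nu_\ell-\nu^\sharp_\ell$. Let $\theta_i$ attain the maximum for~$v_i$,
and put
$$
p_i(n)=\sum_{\xi\in\T[v_i]}b_{i,\xi}\,e\big((\theta_i+\xi)n\big),\qquad
b_{i,\xi}=\overline{\hat f(\theta_i+\xi)}\big/\|f\|_{(v_i)} .
$$
Then $\sum_nf(n)p_i(n)>\varepsilon$ and $\sum_\xi|b_{i,\xi}|^2=1$, and
$b_{i,\xi}\ll\delta/\varepsilon$ by~(\ref{eqn:unif}). For $i\ne i'$, the
differences $\xi-\xi'$ with $\xi\in\T[v_i]$ and $\xi'\in\T[v_{i'}]$ run once
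through $\T[v_iv_{i'}]$, whose points are $\gg Y^{-4s}\ge Y/M$ apart. So
by~(\ref{eqn:W}) at most one pair $(\xi,\xi')$ contributes to
$\sum_nW(n/M)p_i(n)\overline{p_{i'}(n)}$, and this sum is
$O(M^d\delta^2/\varepsilon^2)$. For $i=i'$ it is $O(M^d)$. The Cauchy--Schwarz
inequality and~(\ref{eqn:l2}) now give
$$
(J\varepsilon)^2\le\Big|\sum_nf(n)\sum_ip_i(n)\Big|^2
\ll L^k\big(J+J^2\delta^2/\varepsilon^2\big).
$$
Since $L^k\delta^2=o(\varepsilon^4)$, it follows that $J\ll L^{3k+2}$.

Choose a maximal family of pairwise coprime bad moduli. Let $\cP'_\ell$ consist
of the elements of~$\cP_\ell$ that divide no member of the family. We have
removed $L^{O(1)}$ elements, of total measure $L^{O(1)}Y^{-d}$. By maximality, no
modulus formed from the remaining primes is bad. Let $\nu'_\ell$ be defined
like~$\nu_\ell$, with $\mu_\ell$ conditioned on~$\cP'_\ell$. Then
$\nu'_\ell-\nu_\ell$ has $\ell^1$-norm at most $L^{O(1)}Y^{-d}$ and is
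$O(L^kM^{-d})$ everywhere. Thus $\nu'_\ell$ satisfies the bound~(\ref{eqn:l2}),
and $\|\nu'_\ell-\nu_\ell\|^2_{(v)}\le L^{O(1)}Y^{-d}$ by~(\ref{eqn:sieve}). We
conclude that
\begin{equation}\label{eqn:good}
\|\nu'_\ell-\nu^\sharp_\ell\|_{(v)}\ll\varepsilon
\end{equation}
for every modulus~$v$ formed from the remaining primes.

\medskip\noindent{\em Step 3: replacing the primes by the model.}
Put $\alpha_\ell=\kappa_\ell q_{\ell,1}\cdots q_{\ell,s}=\tau_\ell Y^s$. For
large~$Y$ these three elements are pairwise coprime, because elements of
different sets~$\cP_\ell$ have different norms. Let
$$
\Gamma=\{n\in\OO^3:\alpha_1n_1+\alpha_2n_2=\alpha_3n_3\}.
$$
For finitely supported functions $f_1,f_2,f_3$ on~$\OO$ we have
\begin{equation}\label{eqn:tri}
\Big|\sum_{n\in\Gamma}f_1(n_1)f_2(n_2)f_3(n_3)\Big|
\le\Nm(\alpha_2\alpha_3)^{-1/2}\,\|f_1\|_{(\alpha_2\alpha_3)}\,\|f_2\|_2\,\|f_3\|_2,
\end{equation}
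and likewise with the indices permuted. Indeed, the sum equals
$$
\int_\T\hat f_1(\alpha_1\theta)\,\hat f_2(\alpha_2\theta)\,
\hat f_3(-\alpha_3\theta)\,d\theta .
$$
Replace $\theta$ by $\theta+\xi_1+\xi_2+\xi_3$ and average over
$\xi_\ell\in\T[\alpha_\ell]$. The $\ell$-th factor does not depend on~$\xi_\ell$.
So the sum over the~$\xi_\ell$ is the trace of a product of three matrices, and
is at most the product of their Hilbert--Schmidt norms. By coprimality,
$\alpha_1(\xi_2+\xi_3)$ runs once through $\T[\alpha_2\alpha_3]$, so the first of
these norms is at most $\|f_1\|_{(\alpha_2\alpha_3)}$. The squares of the other
two have integrals $\Nm(\alpha_1\alpha_3)\|f_2\|_2^2$ and
$\Nm(\alpha_1\alpha_2)\|f_3\|_2^2$. Applying the Cauchy--Schwarz inequality and
dividing by $\Nm(\alpha_1\alpha_2\alpha_3)$ gives~(\ref{eqn:tri}).

The left side of~(\ref{eqn:count}) and the main term are positive functionals
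of~$\psi$, and the latter is uniformly bounded on functions bounded by~$1$ with a
given compact support. So we may assume that $\psi$ is a smooth function of
$(A_1,A_2)$. The expectation in~(\ref{eqn:count}) is
\begin{equation}\label{eqn:sum}
\sum_{n\in\Gamma}\psi\big(\alpha_1n_1/Y^k,\alpha_2n_2/Y^k\big)\,
\nu'_1(n_1)\nu'_2(n_2)\nu'_3(n_3).
\end{equation}
By Fourier inversion, the factor~$\psi$ is an absolutely convergent integral of
additive characters in $n_1$ and~$n_2$. Multiplication by such characters does
not change the norms in~(\ref{eqn:tri}). Also
$\|f\|_{(\kappa v)}^2\le\Nm(\kappa)\|f\|_{(v)}^2$. So by~(\ref{eqn:l2}),
(\ref{eqn:good}) and~(\ref{eqn:tri}), we may replace the $\nu'_\ell$ by the
$\nu_\ell^\sharp$ in~(\ref{eqn:sum}), one at a time, with an error
$$
\ll Y^{-sd}\,\varepsilon\,L^kM^{-d}=Y^{-kd}/L .
$$

\medskip\noindent{\em Step 4: the main term.}
Expand the three functions~$\nu^\sharp_\ell$. We get $O(Q^6)$ sums over~$\Gamma$
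of a character $e(-\xi_1n_1-\xi_2n_2-\xi_3n_3)$, of order at most~$Q^3$, against
a weight that is uniformly smooth at scale~$M$. As the $\alpha_\ell$ generate the
unit ideal, $\Gamma$ is generated over~$\OO$ by $(\alpha_2,-\alpha_1,0)$,
$(\alpha_3,0,\alpha_1)$ and $(0,\alpha_3,\alpha_2)$, which have size $O(Y^s)$. So
in Poisson summation on~$\Gamma$, the non-zero frequencies have size
$\gg Q^{-3}Y^{-s}\gg Y/M$, and they contribute $o(Y^{-kd})$ in all.

The frequency zero occurs only if the character is trivial on~$\Gamma$. Since
$\OO^3/\Gamma\cong\OO$, this means that
$(\xi_1,\xi_2,\xi_3)=(\alpha_1\xi,\alpha_2\xi,-\alpha_3\xi)$ for a unique
$\xi\in\T$. Then $\qq(\xi)$ has norm at most~$Q^3$, so it is coprime to the given
primes, and $\qq(\alpha_\ell\xi)=\qq(\kappa_\ell\xi)$. Hence the sum of the
coefficients of the trivial characters does not depend on the given primes. As
$Y\to\infty$ it tends to the absolutely convergent series
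\begin{align*}
\sing(\kappa)&=\sum_\xi\lambda(\kappa_1\xi)\lambda(\kappa_2\xi)\lambda(\kappa_3\xi)\\
&=\prod_{\pp\mid\kappa_1\kappa_2\kappa_3}\Big(1+\frac1{\Nm\pp-1}\Big)
\prod_{\pp\nmid\kappa_1\kappa_2\kappa_3}\Big(1-\frac1{(\Nm\pp-1)^2}\Big).
\end{align*}
This is positive, by the hypothesis on the primes of norm~$2$.

Finally, $n\mapsto(\alpha_1n_1,\alpha_2n_2)$ maps $\Gamma$ onto a subgroup of
index $\Nm(\alpha_1\alpha_2\alpha_3)$ in~$\OO^2$. If $\alpha_\ell n_\ell=Y^kA_\ell$,
then
$$
\frac{r_\ell(n_\ell/M)}{M^d\Nm\alpha_\ell}
=\frac{\rho_\ell(A_\ell/\tau_\ell)}{Y^{kd}\Nm A_\ell}.
$$
So the term of frequency zero is $Y^{-kd}$ times the integral
in~(\ref{eqn:count}), and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
Let $a$, $b$ and $t$ be as in the statement, and write $a=w_1-w_3$ and
$b=w_2-w_3$ as in Lemma~\ref{lem:adm}. After enlarging~$S_1$, we may assume that
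every prime of norm~$2$ lies in one of the~$S_\ell$. Choose distinct rational
primes $p_1,p_2,p_3$ that are coprime to all three sets. Let $\Lambda_\ell$ be
the group generated by~$p_\ell$ and $\OO^\times\cap G$. By the unit theorem it is
discrete and cocompact in~$G$, and $\Log$ maps $\Lambda_\ell\otimes\R$
isomorphically onto~$\R^\Sigma$. Let $j_\ell:\R^\Sigma\to V_\R$ be the inverse of
this isomorphism.

Let $H_\Omega=\{A\in H:A_1/A_3\in\Omega\}$. For $y\in V_\R^3$ and
$A\in H_\Omega$, put $y'_\ell=y_\ell+j_\ell\Log A_\ell$ and
$$
\Psi(y;A)=\Phi(y'_1-y'_3,\ y'_2-y'_3;\ A_1/A_3).
$$
This is a finite sum of continuous functions of~$A$ times polynomials in~$y$. Let
$n\ge1$ be a bound for the degrees of these polynomials.

\medskip\noindent{\em Claim:} Let $u_\ell\in\OO\cap G$ have $S_\ell$ as its set
of prime divisors, and let $y^0_\ell=[u_\ell]-j_\ell\Log u_\ell$. Then
$\Psi(y^0;A)=0$ for all $A\in H_\Omega$.

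\begin{proof}
Let $\chi\ge0$ be continuous, with compact support in~$H_\Omega$. On the set
where $\chi>0$ we can write $\Psi(y;A)=\sum_ih_i(A)R_i(y)$, where the $R_i$ are
polynomials of degree at most~$n$ and the $h_i$ are continuous on~$H_\Omega$ and
orthonormal for the measure $\chi\,dA$. Since $\chi$ is arbitrary, it suffices to
show that $R_i(y^0)=0$ for all~$i$.

Choose the functions~$\omega_\ell$ so that
$\sum_{\gamma\in\Lambda_\ell}\omega_\ell(\gamma t)$ is constant in~$t$. The
constant is $1/\vol(G/\Lambda_\ell)$, and the convolution powers~$\rho_\ell$ have
the same property. Translating $\omega_\ell$ by a power of~$p_\ell$, we can make
the norms on the three supports disjoint and as small as we like. We make them so
small that the following holds: if $\gamma\in\Lambda_\ell$, and $u_\ell\gamma$
times a non-empty product of points in the support of~$\omega_\ell$ is the
$\ell$-th coordinate of a point in the support of~$\chi$, then $\Nm\gamma\ge1$.
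Such a~$\gamma$ lies in~$\OO$.

Let $s=2n$, fix $k>5s$, and take the sets~$\cP'_\ell$ of Lemma~\ref{lem:count}.
For $z=(q_1,q_2,q_3)$ in $\cP'=\cP'_1\times\cP'_2\times\cP'_3$, let
$y(z)\in V_\R^3$ have the components $[q_\ell]-j_\ell\Log(q_\ell/Y)$. Let
$z_1,\dots,z_k$ be independent random elements of~$\cP'$, with the law used in
the lemma, and put
$$
f_i(z_1,\dots,z_k)=R_i\big(y^0+y(z_1)+\dots+y(z_k)\big).
$$
For $\gamma\in\Lambda_1\times\Lambda_2\times\Lambda_3$, let $B_\ell$ be the
product of $u_\ell\gamma_\ell$ and the $\ell$-th components of $z_1,\dots,z_k$.
Since $[\gamma_\ell]=j_\ell\Log\gamma_\ell$, we have
$$
[B_\ell]=\big(y^0+y(z_1)+\dots+y(z_k)\big)_\ell+j_\ell\Log(B_\ell/Y^k).
$$
So if $B_1+B_2=B_3$ and $\chi(B/Y^k)>0$, then the hypothesis of the proposition
at $x=B_1/B_3$ says that
\begin{equation}\label{eqn:rel}
\sum_ih_i(B/Y^k)\,f_i(z_1,\dots,z_k)=0 .
\end{equation}

For $\psi$ one of the functions $\chi h_ih_{i'}$, and $f$ a function of
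$z_1,\dots,z_k$, define
$$
\langle\psi,f\rangle=Y^{kd}\prod_\ell\vol(G/\Lambda_\ell)\
\sum_\gamma\frac{\E\big[1_{B_1+B_2=B_3}\,\psi(B/Y^k)\,f\big]}{\sing(u\gamma)}.
$$
Here $\gamma$ runs over the finite set, independent of~$Y$, that is allowed by
the supports of~$\chi$ and the~$\omega_\ell$. For each such~$\gamma$, the
elements $\kappa_\ell=u_\ell\gamma_\ell$ satisfy the hypotheses of
Lemma~\ref{lem:count}. Suppose that $f$ depends on only $s$ of the variables.
Condition on these variables and apply the lemma. The sum over~$\gamma$ of
$\prod_\ell\rho_\ell(A_\ell/\tau_\ell)$ is $\prod_\ell\vol(G/\Lambda_\ell)^{-1}$,
whatever the given primes are. Therefore
\begin{equation}\label{eqn:indep}
\langle\psi,f\rangle=\Big(\int_H\psi\,dA\Big)\,\E f+o(1)\,\E|f|,
\end{equation}
uniformly in~$f$.

As $R_i$ has degree at most~$n$, the function~$f_i$ is a sum of functions of at
most $n$ of the variables. By Hoeffding's decomposition~\cite{hoeffding}, we can
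write $f_i=\sum_{|I|\le n}f_{i,I}$, where $f_{i,I}$ depends only on the variables
indexed by $I\subset\{1,\dots,k\}$ and the summands are orthogonal. In particular
$\E f_{i,I}^2\le\E f_i^2$. Each product $f_{i,I}f_{i',I'}$ depends on at most $s$
variables, and the number of these products is independent of~$Y$. We
square~(\ref{eqn:rel}), apply~(\ref{eqn:indep}) to each product, and use the
orthonormality of the~$h_i$. This gives
$$
0=\sum_{i,i'}\langle\chi h_ih_{i'},\,f_if_{i'}\rangle
=(1+o(1))\sum_i\E f_i^2 .
$$
So for large~$Y$, each $f_i$ vanishes at every point of~$(\cP')^k$, including the
points of the diagonal.

Now do this for the $n+1$ values $k=5s+1,\dots,5s+n+1$. The corresponding
sets~$\cP'$ have measure tending to one, so for large~$Y$ they have a common
element~$z$. Then $R_i(y^0+k\,y(z))$ is a polynomial in~$k$ of degree at most~$n$
with $n+1$ zeros. So it vanishes at $k=0$, which proves the claim.
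\end{proof}

The classes~$[u_\ell]$ allowed in the claim are the points of a lattice in
$V(S_\ell)_\R$ that lie in a non-empty open cone, so they are Zariski dense in
$V(S_\ell)_\R$. Hence $\Psi(y;A)=0$ for $y_\ell=w_\ell-j_\ell\Log w_\ell$ and all
$A\in H_\Omega$. Choose $A_3\in G$ with $\Log A_3=\Log w_3$, and put $A_1=tA_3$
and $A_2=(1-t)A_3$. Then $\Log A_\ell=\Log w_\ell$ for all~$\ell$, so that
$y'_\ell=w_\ell$. Thus $\Phi(a,b;t)=\Psi(y;A)=0$.
\end{proof}

We turn to Theorem~\ref{thm:main}. The plan is to find coordinates on~$\Sel_r$ in
which $c(x)$ is given by $[x]$, $[1-x]$ and some continuous functions of~$x$.
They come from the single-valued periods of Beilinson--Deligne~\cite{bd} and
Brown~\cite{brown:sv}, whose construction we recall.

Let $\sigma\in\Sigma$. After tensoring with~$\C$, the canonical fibre functor is
identified with the Betti realization at~$\sigma$. So it carries two complex
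conjugations, one for each rational structure. The canonical conjugation followed
by the Betti conjugation is a tensor automorphism~$\phi_\sigma$, which acts on
$\Q(m)$ by~$(-1)^m$. Thus $\phi_\sigma=g_\sigma\cdot(-1)$, with
$g_\sigma\in U(\C)$ and $-1\in\mathbf{G}_m$. On an extension of $\Q(0)$ by
$\Q(m)$ with period $\varpi\in\C/(2\pi i)^m\Q$, evaluation at~$g_\sigma$ gives
$\pm(\varpi-(-1)^m\overline\varpi)$, which up to sign is twice Beilinson's
regulator.

For $m\ge2$, let $\Sigma_m=\Sigma$ if $m$ is odd, and let $\Sigma_m$ be the set
of non-real embeddings in~$\Sigma$ if $m$ is even. By Borel's
theorem~\cite{borel} and the comparison of the two regulators~\cite{burgos}, the
regulators at the places in~$\Sigma_m$ give an isomorphism
$K_{2m-1}(F)\otimes\R\cong\R^{\Sigma_m}$. So if $\Delta'$ is the reduced
coproduct, the linear map
\begin{equation}\label{eqn:inj}
\cA_m\otimes\C\to(\cA\otimes\cA\otimes\C)\oplus\C^{\Sigma_m},\qquad
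f\mapsto\big(\Delta'f,\ (f(g_\sigma))_{\sigma\in\Sigma_m}\big)
\end{equation}
is injective. Let $E=\bigoplus_{m=2}^r(\lie_m\otimes\C)^{\Sigma_m}$. For
$c\in\Sel_r(\C)$, let $\vartheta(c)\in E$ have as its $(m,\sigma)$-component the
part of degree~$m$ of $\log c(g_\sigma)$.

\begin{lem}\label{lem:coord}
Every polynomial function on $\Sel_r(\C)$ has the form
$P(c_{e_0},c_{e_1},\vartheta(c))$, with $P$ a polynomial on
$V_\C\times V_\C\times E$.
\end{lem}

\begin{proof}
We show by induction on $m=|w|$ that $c_w$ is given by a polynomial map in
$(c_{e_0},c_{e_1},\vartheta(c))$. Let $m\ge2$. The coefficient of~$w$
in~(\ref{eqn:cocycle}) expresses $\Delta'c_w$ as a polynomial in the $c_{w'}$
with $|w'|<m$. For $\sigma\in\Sigma_m$, the number $c_w(g_\sigma)$ is the
coefficient of~$w$ in $\log c(g_\sigma)$ plus a polynomial in the
$c_{w'}(g_\sigma)$ with $|w'|<m$. Now apply a linear left inverse
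of~(\ref{eqn:inj}).
\end{proof}

\begin{lem}\label{lem:arch}
There is a continuous map $\Theta:\Omega_0\to E$ with
$\vartheta(c(x))=\Theta(x)$ for all $x\in F\cap\Omega_0$. For every non-empty
open $\Omega\subset\Omega_0$, the points $(\Log t,\Log(1-t),\Theta(t))$ with
$t\in\Omega$ are Zariski dense in $\C^\Sigma\times\C^\Sigma\times E$.
\end{lem}

\begin{proof}
Let $I(z)\in\Pi_r(\C)$ be the series of iterated integrals along a path from the
base point to~$z$. It is holomorphic in~$z$, and it is real for the straight path
to $z\in(0,1)$. Iterated integrals for distinct words are linearly
independent~\cite{chen}, and every regular function on~$\Pi$ is a linear
combination of coefficients of words. So the values of~$I$ on any disc or
interval are Zariski dense in~$\Pi_r(\C)$.

Let $\phi$ be the automorphism of~$\Pi_r(\C)$ induced by~$\phi_\sigma$. It does
not depend on~$\sigma$, since $X$ and the base point are defined over~$\Q$, and
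it acts on~$\lie_m$ by $(-1)^m$ modulo terms of higher degree. On the torsor of
paths to $z=\sigma x$, the canonical conjugation fixes the point~$1$, and the
Betti conjugation fixes the point~$I(z)$, which comes from a topological path.
The Betti conjugation of the group is $g\mapsto\phi(\overline g)$. Also
$\mathbf{G}_m$ fixes the point~$1$. Writing $1=I(z)\cdot I(z)^{-1}$, we find that
$c(x)(g_\sigma)=\cL(\sigma x)$, where
$$
\cL(z)=I(z)\,\phi\big(\overline{I(z)}\big)^{-1}.
$$
The function~$\cL$ does not depend on the path, because a change of path
multiplies $I(z)$ on the right by an element fixed by the Betti conjugation. We
let the $(m,\sigma)$-component of $\Theta(t)$ be the part of degree~$m$ of
$\log\cL(\sigma t)$. Note that the part of degree one of $\log\cL(z)$ is
$2\log|z|\,e_0+2\log|1-z|\,e_1$.

A product of Zariski dense sets is Zariski dense, so we may prove the density at
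each place separately. Suppose that $\sigma$ is not real. A polynomial that
vanishes on $\cL(z)$ for $z$ in a disc still vanishes when $z$ and $\overline z$
vary independently. So it vanishes on $I(z)g$ for some fixed~$g$, and hence on
all of~$\Pi_r(\C)$. Suppose that $\sigma$ is real. Then
$\cL(z)=I(z)\phi(I(z))^{-1}$ on $(0,1)$, and it suffices to show that the map
sending $g\in\Pi_r(\C)$ to the part of odd degree of $\log(g\,\phi(g)^{-1})$ is
dominant. Its differential at the identity, restricted to the Lie polynomials of
odd degree, is triangular with all diagonal entries equal to~$2$. So the map is
dominant.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}. By
Proposition~\ref{prop:easy} and Lemma~\ref{lem:coord}, it suffices to prove the
following. If $P$ is a polynomial on $V_\C\times V_\C\times E$ such that
$P([x],[1-x],\Theta(x))=0$ for all $x\in F\cap\Omega$, then $P(a,b,\cdot)=0$ for
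every admissible pair~$(a,b)$.

By Lemma~\ref{lem:adm}, such a pair lies in the complexification of a space
$$
Z=\{(w_1-w_3,\,w_2-w_3):w_\ell\in V(S_\ell)_\R\},
$$
all of whose elements are admissible. We may assume that $S_1$ and $S_2$ are
non-empty. Then $\Log\times\Log$ maps $Z$ onto $\R^\Sigma\times\R^\Sigma$. Let
$Z_0$ be the kernel of this map and let $j$ be a linear section. Apply
Proposition~\ref{prop:indep} to the real and imaginary parts of
$P(a,b,\Theta(t))$. We get
$$
P\big(z_0+j(\Log t,\Log(1-t)),\ \Theta(t)\big)=0
\qquad\text{for all }z_0\in Z_0\text{ and }t\in\Omega .
$$
For fixed~$z_0$, the left side is a polynomial in $\Log t$, $\Log(1-t)$ and
$\Theta(t)$, and by Lemma~\ref{lem:arch} this polynomial is zero. Hence $P$
vanishes on $Z\times E$, and therefore on $Z_\C\times E$. This proves
Theorem~\ref{thm:main}.

\end{document}
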